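\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Cor}[subsection]{Corollary}
\numberwithin{equation}{section}
\newcommand\on{\operatorname}
\newcommand\Bun{\on{Bun}}
\newcommand\Loc{\on{Loc}}
\newcommand\Pic{\on{Pic}}
\newcommand\oPic{\overline{\on{Pic}}}
\newcommand\Jac{\on{Jac}}
\newcommand\oJac{\overline{\on{Jac}}}
\newcommand\Hom{\on{Hom}}
\newcommand\Nm{\on{Nm}}
\newcommand\Fr{\on{Fr}}
\newcommand\AJ{\on{AJ}}
\newcommand\Conn{\on{Conn}}
\newcommand\ZZ{\mathbb Z}
\newcommand\Gm{\mathbb G_m}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\fc{\mathfrak c}
\newcommand\fu{\mathfrak u}
\newcommand\fv{\mathfrak v}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cO{\mathcal O}
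\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cS{\mathcal S}
\newcommand\oS{\overline\Sigma}
\newcommand\tG{\widetilde G}
\newcommand\tx{\tilde x}

\begin{document}

\title[Geometric Langlands correspondence for all groups and primes]{Geometric Langlands correspondence for $\cD$-modules in prime characteristic: all reductive groups and all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a smooth projective curve $X$ of genus at least $2$ in characteristic $p>0$ and a connected reductive group $G$ with dual $\check G$. We identify the derived category of quasi-coherent sheaves on an open substack of $\Loc_{\check G}$ with a localization of the derived category of crystalline $\cD$-modules on $\Bun_G$. There is no restriction on $G$ or on $p$. This was known for $GL(n)$, and for semisimple groups when $p$ does not divide the order of the Weyl group. Unless $p=2$ and $G$ has a direct factor $SO(2n+1)$, we also prove the Hecke eigenvalue property for all minuscule coweights.

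The main tools are a Hitchin base which is a stack at bad primes, and local spectral curves, which replace the wildly ramified cameral cover.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The conjecture in characteristic $p$}
Let $k$ be an algebraically closed field of characteristic $p>0$ and $X$ a smooth connected projective curve of genus $g>1$ over $k$. Let $G$ be a connected reductive group with Weyl group $W$ and dual group $\check G$ over $k$. The geometric Langlands conjecture compares $\cD$-modules on $\Bun_G$ with quasi-coherent sheaves on the stack $\Loc_{\check G}$ of $\check G$-bundles with connection. Our differential operators have no divided powers. They therefore define a gerbe $\cD$ on $T^*\Bun_G^{(1)}$, and $\cD$-modules can be localized to open substacks of that stack.

Bezrukavnikov and Braverman \cite{BB} constructed the correspondence for $GL(n)$ over the locus of smooth spectral curves. They proved the Hecke eigenvalue property for $n<p$. Groechenig \cite{Gr} extended the equivalence to integral spectral curves for large $p$. Chen and Zhu \cite{CZ} constructed the generic equivalence for semisimple $G$ with $p\nmid|W|$, and left its compatibility with Hecke functors aside.

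\subsection{The results}
We remove all hypotheses on the group and the prime.

\begin{Thm}\label{T:intro}
For every $G$ and every $p$ there are open substacks $M^0\subset T^*\Bun_G^{(1)}$ and $\Loc^0\subset\Loc_{\check G}$, mapping onto a dense open part $\cB^0$ of a common Hitchin base, and a $\cB^0$-linear equivalence
$$\Phi_G:D(\Loc^0)\simeq D(M^0,\cD).$$
\end{Thm}

For $GL(n)$ the open substacks are those of \cite{BB}. For $p\nmid|W|$ they contain those of \cite{CZ}. There are two cases, according to whether the following condition holds:
$$\text{no coroot of $G$ is divisible by $p$ in the cocharacter lattice.}\leqno(*)$$
It fails only if $p=2$ and $G$ has a direct factor $SO(2n+1)$, $n\ge1$.

Under $(*)$ the fibers of $M^0\to\cB^0$ are abelian varieties, up to components and automorphisms (Theorem \ref{T:main}). We then prove the Hecke property for every minuscule coweight (Theorem \ref{T:hecke}). In particular the condition $n<p$ of \cite{BB} is unnecessary. When $(*)$ fails, all the fibers are singular and the kernel is a Cohen--Macaulay sheaf (Theorem \ref{T:odd}).

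We make no claim over the complement of $\cB^0$. For non-minuscule coweights we obtain a Hecke property only away from the branch locus. When $(*)$ fails we prove only the equivalence.

\subsection{The Hitchin system at small primes}
The plan is that of \cite{BB,CZ}: local systems are identified with multiplicative splittings of $\cD$ by means of Abel--Jacobi maps. At small primes several of its ingredients are missing. There may be no Kostant section, and $W$ need not act faithfully on the Cartan subalgebra. The regular centralizer may fail to be smooth, and every cameral curve may be singular.

We use as a base the Whittaker quotient of Kostant, taken as a stack over the Witt vectors. (For regular centralizers under restrictions on $p$, see \cite{Ri,BC}. Integral Whittaker quotients have also been considered by Devalapurkar.) Outside codimension two this stack looks like the base of a group of type $A$. This provides local spectral curves. The key point is that they cause no loss of information on $1$-forms, in spite of wild ramification (Lemma \ref{L:forms}).

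The trivializations along walls in \S\ref{SS:data} come from Donagi and Gaitsgory \cite{DG}. The lattice computation in \S\ref{SS:iso} follows the idea of Donagi and Pantev \cite{DP}. When $(*)$ fails we adapt Arinkin's autoduality \cite{Ar} to characteristic $2$, and we extend an isomorphism of gerbes from a dense open set, as in \cite{Gr}.

Sections \ref{S:FM} and \ref{S:diff} concern Fourier--Mukai transforms and differential operators. Section \ref{S:reg} contains the Lie theory. Sections \ref{S:main} and \ref{S:odd} prove the two cases of Theorem \ref{T:intro}, and Section \ref{S:hecke} treats the Hecke functors.

\section{Fourier--Mukai transforms}\label{S:FM}

\subsection{Conventions}
We write $D(Z)$ for the quasi-coherent derived category of a stack $Z$, and $D(Z,\cG)$ for its twist by a $\Gm$-gerbe $\cG$. Torsors are fppf torsors, and quotients are stack quotients.

\emph{Hartogs' lemma} means the following. Let $Z$ be normal and let $Z'\subset Z$ be open with complement of codimension $\ge2$. A morphism over $Z'$ from a flat $Z$-scheme to an affine $Z$-scheme extends uniquely over $Z$. In particular, isomorphisms of flat affine $Z$-schemes extend.

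\subsection{Group stacks}
Call a commutative group stack $P$ over a base \emph{abelian} if it is fppf locally $\pi\times A\times BZ$. Here $\pi$ is a finitely generated abelian group, $A$ is an abelian scheme, and $Z$ is diagonalizable of finite type, possibly non-smooth. The dual $P^\vee=\Hom(P,B\Gm)$ is then locally $X^*(Z)\times A^\vee\times B\Hom(\pi,\Gm)$. Both stacks are smooth over the base.

\begin{Lem}\label{L:FM}
Let $\cG$ be an extension of an abelian stack $P$ by $B\Gm$ which is killed by $p$. The stack $\cS$ of splittings of this extension is a $P^\vee$-torsor. The universal splitting defines an equivalence $D(\cS)\simeq D(P,\cG)$.
\end{Lem}

\begin{proof}
Both assertions are fppf local on the base. The sheaves $\mathcal Ext^2(\pi,\Gm)$ and $\mathcal Ext^1(Z,\Gm)$ vanish. The $p$-torsion of $\mathcal Ext^2(A,\Gm)$ is a quotient of $\mathcal Ext^1(A[p],\Gm)=0$. So $\cG$ splits locally. The functor is then the product of Mukai's equivalence and the identification of representations of a diagonalizable group with graded modules; cf.\ \cite[\S2]{BB}.
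\end{proof}

\subsection{Curves with double points}
The rest of this section is used only in Section \ref{S:odd}. Let $\Sigma\to S$ be a flat projective family of geometrically integral curves over a $k$-scheme $S$. Assume that all singularities are planar of multiplicity $2$. Let $\oPic$ be the stack of torsion-free sheaves of rank one on the fibers.

We recall three facts from \cite{AIK,AK}. The stack $\oPic$ is flat over $S$. The components of its fibers are integral local complete intersections, in which line bundles are dense. The Abel map $Z\mapsto I_Z^\vee$ from $\on{Hilb}^N(\Sigma/S)$ is smooth for $N\gg0$.

The Deligne pairing $\langle F,F'\rangle$ is a line bundle on the part of $\oPic\times_S\oPic$ where $F$ or $F'$ is invertible. Let $\cQ$ be its direct image to $\oPic\times_S\oPic$.

\begin{Prop}\label{P:double}
The sheaf $\cQ$ commutes with base change and is flat over each factor, with maximal Cohen--Macaulay fibers. It defines an autoequivalence of $D(\oPic)$.
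\end{Prop}

In characteristic $0$ this is due to Arinkin \cite{Ar}. Formula \eqref{E:norm} and the argument of Step 2 are his. The resolution in Step 1 replaces averaging over a symmetric group.

\begin{proof}
We may assume that $S$ is smooth, and that the family is versal and has a section in its smooth locus.

\emph{Step 1.} Near a double point, $F$ is a free $k[[t]]$-module of rank $2$. The second coordinate $y$ acts on it as $c(t)+t^m\phi_0$, with $\phi_0$ non-scalar modulo $t$. Thus $F$ is invertible on a partial normalization of colength $m$, and is locally isomorphic to the ideal $(t^m,y-c)$. Hence, up to twists by the section, the Abel maps restricted to \emph{curvilinear} subschemes $Z$ form a smooth cover of $\oPic$.

For a point $(Z,F')$ over a ring $A$, with $Z$ of length $N$, put
\begin{equation}\label{E:norm}
\mathcal N=\textstyle\bigwedge^N_A(F'|_Z)\otimes_{\Gamma^N_A\cO_Z}A .
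\end{equation}
Here $\Gamma^N$ denotes symmetric tensors, which act on $A$ by the norm. Where $F'$ is invertible near $Z$ we have $\mathcal N=\langle I_Z^\vee,F'\rangle\otimes\det\cO_Z$. This holds outside codimension two in each fiber over $S$. By symmetry, the first assertion follows once $\mathcal N$ is known to be flat over the stack of sheaves $F'$, with maximal Cohen--Macaulay fibers.

The module $\mathcal N$ is a tensor product over the connected components of $Z$, and the question is \'etale local. So let $\Sigma\subset T\times\mathbb A^1$ be finite over a smooth affine curve $T$. Let $F'$ be a free $\cO(T)$-module $V$ with an endomorphism $\phi$. Let $Z$ be the graph of a function $c$ over a divisor of degree $N$ in $T$. We allow all such graphs, whether or not they lie in $\Sigma$. They form a smooth scheme of dimension $2N$.

The Koszul complex of $\phi-c:V\to V$, with terms
$$\textstyle\big(\Gamma^aV\otimes\bigwedge^{N-a}V\big)\otimes_{\Gamma^N\cO(T)}A,\qquad 0\le a\le N,$$
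has $H_0=\mathcal N$. Its terms are locally free. Indeed, they are sums of direct images of line bundles on products of symmetric powers of $T$, and these products are finite and flat over $\on{Sym}^NT$.

Fix $F'$ over a field. If $Z$ has a point outside $\Sigma$, then $\phi-c$ is invertible there, so the complex has an exact tensor factor and is exact. The remaining $Z$ form a set of codimension $N$. By the acyclicity lemma the complex is a resolution. Hence $\mathcal N$ is flat in $F'$, with Cohen--Macaulay fibers of pure dimension $N$. At a generic point of its support $Z$ avoids the singularities, and there $\mathcal N$ is an invertible sheaf on $\on{Hilb}^N(\Sigma)$. So $\mathcal N$ is scheme-theoretically supported on $\on{Hilb}^N(\Sigma)$, as required.

\emph{Step 2.} Split off $\ZZ\times B\Gm$ and consider the compactified Jacobian $\oJac$, of relative dimension $d$. The complement of $\Jac$ has codimension $\ge2$, so the relative canonical bundle comes from $S$. Put
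$$\Psi=Rp_{13*}(p_{12}^*\cQ^\vee\otimes p_{23}^*\cQ)[d].$$

The curves with $\delta$-invariant equal to $\delta$ have codimension $\ge\delta$ in $S$. Indeed, $y^2+a_1(t)y+a_2(t)$ has $\delta$-invariant $\ge m$ at $t=0$ exactly when $t^m\mid a_1$ and $t^{2m}\mid a_2$ after a substitution $y\mapsto y+c(t)$ with $\deg c<m$. Allowing the point to move, this has codimension at least $3m-m-1\ge m$.

Let $(F_1,F_2)\in\on{supp}\Psi$. Some cohomology group of $\cQ_{F_1}^\vee\otimes^L\cQ_{F_2}$ is non-zero. It is a weight one representation of the commutative extension $\langle F_1,-\rangle^{-1}\langle F_2,-\rangle$ of $\Jac$ by $\Gm$. An eigenvector splits this extension. Hence $F_1\simeq F_2$ on the smooth part of the curve.

So for given $F_1$ there are only countably many possibilities for the line bundle induced by $F_2$ on the normalization. Working over an uncountable field, we see that $F_2$ varies in dimension $\le\delta$, and symmetrically for $F_1$. Therefore $\on{supp}\Psi$ has codimension $\ge d$, and each component of codimension $d$ meets $\Jac\times_S\Jac$.

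By Step 1 the sheaf inside $Rp_{13*}$ is maximal Cohen--Macaulay, with dual $p_{12}^*\cQ\otimes p_{23}^*\cQ^\vee$. By Serre duality, both $\Psi$ and $R\mathcal Hom(\Psi,\cO)[d]$ lie in degrees $\le0$. With the bound on the support, this makes $\Psi$ a Cohen--Macaulay sheaf of codimension $d$.

Its fiber at $(F_1,F_2)$ is dual to $\Hom(\cQ_{F_2},\cQ_{F_1})$. For line bundles $F_i$ a non-zero map is an isomorphism, and restriction along the Abel map of the curve gives $F_1\simeq F_2$. So $\Psi$ is supported on the diagonal. Its fibers there are one-dimensional, and generically it is a line bundle on the diagonal by Mukai's theorem. Hence it is a line bundle on the diagonal. The same holds for the composition in the other order.
\end{proof}

\begin{Cor}\label{C:prym}
Let $\Sigma\to\oS$ be finite and flat, with $\oS$ smooth over $S$. Put $\Nm F=\det_{\oS}F\otimes(\det_{\oS}\cO_\Sigma)^{-1}$. Then $\cQ$ induces an equivalence
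$$D(\Nm^{-1}(\cO))\simeq D(\oPic/\Pic\oS).$$
\end{Cor}

\begin{proof}
For $L\in\Pic\oS$ we have $\cQ(F\otimes L,F')=\cQ(F,F')\otimes\langle L,\Nm F'\rangle$. So the equivalence of Proposition \ref{P:double} is linear over $D(\Pic\oS)$. This category acts on the source by tensor product through $\Nm$. It acts on the target by convolution, through its own Fourier transform.

Apply $\Hom_{D(\Pic\oS)}(D(S),-)$. On the target we obtain equivariant objects. On the source we obtain sheaves on the derived fiber of $\Nm$ \cite{BFN}. This is the ordinary fiber: $\Nm$ is flat, being equivariant for $\Pic\Sigma$, which acts transitively on $\Pic\oS$.
\end{proof}

\section{Gerbes and differential operators}\label{S:diff}

The facts in this section are taken from \cite[\S3]{BB} and \cite[Appendix B]{CZ}.

\subsection{The gerbe of a form}
Let $Z=Z_0^{(1)}$ be smooth over $k$ and let $\eta$ be a $1$-form on $Z$. Line bundles on $Z_0$ with a flat connection of $p$-curvature $\eta$ form a gerbe $\cG(\eta)$ on $Z$. The assignment $\eta\mapsto\cG(\eta)$ is the connecting morphism of the sequence of \'etale sheaves
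$$0\to\cO_Z^\times\to\Fr_*\cO_{Z_0}^\times\to\Fr_*\Omega^1_{Z_0,cl}\to\Omega^1_Z\to0.$$
It is therefore additive and compatible with all morphisms of smooth schemes.

For a smooth stack $\mathcal Y$, the Azumaya algebras of differential operators on its charts define a gerbe $\cD$ on $T^*\mathcal Y^{(1)}$. This gerbe is compatible with the cotangent correspondences of smooth morphisms. On a smooth open substack it equals $\cG(\theta)$, where $\theta$ is the canonical $1$-form. As in \cite{BB}, all moduli stacks are classical stacks.

\subsection{Connections along $X$}
Put $C=X^{(1)}$ and $K=\Omega^1_C$, and fix a square root $K^{1/2}$. We view $T^*\Bun_G^{(1)}$ as the stack of $G$-bundles $F$ on $C$ with a section of $\mathfrak g^*_F\otimes K$.

For a $C$-scheme $Z$ and $\eta\in\Gamma(Z,K)$, let $\Conn(Z,\eta)$ be the groupoid of line bundles on $X\times_CZ$ with a connection along $X$ of $p$-curvature $\eta$. These are the splittings of the pull-back of $\cD$ under $\eta:Z\to T^*C$. If $Z$ is smooth, they are thus the sections of $\cG(\eta)$.

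\section{Regular centralizers over the Witt vectors}\label{S:reg}

In this section and the next we assume $(*)$.

\subsection{The Whittaker quotient}
Let $R$ be the ring of Witt vectors of $k$, and take $G,\check G$ split over $R$. Let $\Lambda=X_*(T)=X^*(\check T)$, and let $\Delta\subset\Lambda$ be the set of roots of $\check G$. Put $\fa=\Hom(\Lambda,\mathbb G_a)$. Let $\fa^{rs}$ be the complement of the walls $\alpha=0$, $\alpha\in\Delta$.

By $(*)$, the union of $\fa^{rs}$ and the generic fiber of $\fa$ has complement of codimension $\ge2$. So Hartogs' lemma reduces many constructions to these two open sets. We call this the \emph{codimension two argument}.

Let $(H,\fv)$ be either $(G,\mathfrak g^*)$ or $(\check G,\check{\mathfrak g})$. Let $B$ be the Borel subgroup of $H$, $N$ its unipotent radical, and $N^-$ the opposite one. In both cases the zero weight space of $\fv$ is $\fa$, and the other weights are the roots of $H$. The root vector corresponding to $\alpha\in\Delta$ sends $s\in\fa$ to $\pm\alpha(s)$ times a basis vector of its weight space.

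Let $\fu,\fb,\fb^-\subset\fv$ be the sums of the positive, non-negative and non-positive weight spaces. Let $e$ be the sum of basis vectors of the simple weight spaces. Put
$$\fc=(e+\fb^-)/N^-,\qquad \fv^{reg}=H\cdot(e+\fa),\qquad\tilde\fv=H\times^B\fb .$$
The group $\Gm$ acts on $\fc$ by $t\rho(t)^{-1}$, where $\rho$ is half the sum of the positive coroots of $H$. This action extends to $t=0$ and contracts $\fc$ to $e$.

\begin{Prop}\label{P:reg}
\begin{enumerate}
\item The map $\fa\to\fc$, $s\mapsto e+s$, is finite, flat and $W$-invariant. It is a $W$-torsor over the image of $\fa^{rs}$. The stacks $\fc$ for the two choices of $(H,\fv)$ are canonically and $\Gm$-equivariantly isomorphic.
\item The stabilizer of $e+s$ in $B$ descends to a flat affine commutative group scheme $J_H$ on $\fc$. The set $\fv^{reg}$ is open, and $\fv^{reg}/H$ is the classifying stack of $J_H$ over $\fc$. Over $\fa$ the group $J_H$ maps to the maximal torus of $H$, isomorphically over $\fa^{rs}$.
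\end{enumerate}
\end{Prop}

We write $J=J_G$ and $\check J=J_{\check G}$.

\begin{proof}
(1) Suppose $x\in e+\fb^-$ lies in $nw\fb$, with $n\in N^-$ and $w\in W$. Then $n^{-1}x\in(e+\fb^-)\cap w\fb$. So $w^{-1}$ keeps all simple roots positive, and $w=1$. Thus the preimage of $e+\fb^-$ in $\tilde\fv$ lies over the big cell and equals $N^-\times(e+\fa)$.

It follows that $\fa\to\fc$ is proper and affine, hence finite. It is flat because both sides are smooth of the same dimension. In characteristic $0$ we have $\fc=\fa/\!\!/W$ by Kostant's theorem, so the degree is $|W|$.

Induction on heights shows that $\tilde\fv$ equals $H/T_H\times\fa^{rs}$ over $\fa^{rs}$, where $T_H$ is the maximal torus. There $W$ acts freely over $\fv$, which gives the assertion on torsors. So the finite flat groupoid $\Gamma=\fa\times_\fc\fa$ is $W\times\fa^{rs}$ over $\fa^{rs}$, and is $\fa\times_{\fa/\!\!/W}\fa$ in characteristic $0$. By the codimension two argument it receives a map from $W\times\fa$ and does not depend on $(H,\fv)$. Finally $\fc=\fa/\Gamma$.

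(2) We first show that $Be$ is dense in $\fu$ over any algebraically closed field. In every characteristic $H$ has finitely many orbits on $H\fu$. See \cite{HS} for the adjoint action and \cite{Xue} for the coadjoint one. As in (1), an element of $\fu$ with non-zero simple components lies in $h\fb$ only for $h\in B$. Hence $B$ has a dense orbit in $\fu$, and $N$ has an open orbit in $e+\fu_{\ge2}$, where $\fu_{\ge2}$ is the part of height $\ge2$.

The group $\Gm\ltimes N$, with $\Gm$ acting by $t\rho(t)^{-1}$, preserves this orbit. The stabilizer of one of its points maps onto $\Gm$, so it contains a conjugate of $\Gm$. The orbit therefore contains a $\Gm$-fixed point, and the only such point is $e$.

So the stabilizer of $e$ in $B$ has dimension $\on{rk}H$. By scaling and semicontinuity, the same holds for every $e+s$. Hence $B\times\fa\to\fb$, $(b,s)\mapsto b(e+s)$, is equidimensional and therefore flat. So is its base change $J_H\to\fa$. This group is a torus over $\fa^{rs}$, hence commutative.

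By the proof of (1), an element $h$ with $h(e+s')=e+s$ is uniquely a product $nb$, where $n\in N^-$ gives a point of $\Gamma$ and $b\in J_{H,s'}$. So $H\times\fa\to\fv$ is equidimensional and flat, and $\fv^{reg}$ is open. The map $h\mapsto n$ is a morphism of groupoids $\fa\times_{\fv/H}\fa\to\Gamma$, as one may check in characteristic $0$. It has a section and has kernel $J_H$, which proves (2).
\end{proof}

Let $Q\supset B$ be a parabolic subgroup with Weyl group $W_Q$. Let $\mathfrak q\subset\fv$ be the sum of $\fa$ and the weight spaces of the roots of $Q$. Let $\fc_Q$ be the normalization of $\fc$ in $\fa^{rs}/W_Q$.

\begin{Lem}\label{L:min}
The stack $\fc_Q$ is smooth over $R$, and finite and flat over $\fc$. Its pull-back to $\fv^{reg}$ is the restriction of $H\times^Q\mathfrak q\to\fv$.

Let $V$ be a minuscule representation with lowest weight $\lambda$, and let $W_Q$ be the stabilizer of $\lambda$. Then over $\fv^{reg}$ the natural map from $V\otimes\cO$ to the direct image of $\cO(\lambda)$ is an isomorphism.
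\end{Lem}

\begin{proof}
The scheme $H\times^Q\mathfrak q$ is smooth. It is finite over $\fv^{reg}$, being covered by $\tilde\fv$. Normalization commutes with the smooth surjective base change $\fv^{reg}\to\fc$. This proves the first part.

The second part concerns a map of vector bundles of equal rank, so it can be checked in codimension one. Over $\fa^{rs}$ the map is the weight decomposition. At a generic point of a wall in characteristic $0$ we may pass to a Levi subgroup of semisimple rank one. Then $V$ is a sum of representations of dimension $\le2$, and the claim is the spectral description of a regular $2\times2$ matrix.
\end{proof}

\subsection{Charts of type $A$}\label{SS:chart}
For a geometric point $s$ of $\fa$, let $\Delta_s$ be the set of roots vanishing at $s$, and $W_s$ its Weyl group. Say that $s$ has \emph{type $A$} if all components of $\Delta_s$ have type $A$.

The generic point of a wall in the special fiber has type $A$. Indeed, its roots are proportional modulo $p$. So for $\alpha\ne\pm\beta$ in $\Delta_s$ the number $4-\langle\alpha,\beta^\vee\rangle\langle\beta,\alpha^\vee\rangle$ is divisible by $p$. For $p\ge5$ this leaves $A_1$, and for $p=3$ it leaves $A_1$ and $A_2$. For $p=2$ the elements $\alpha\pm\beta\in2\Lambda$ are not roots, by $(*)$, so $\Delta_s$ is a product of copies of $A_1$.

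Let $s$ have type $A$. Let $I_1$ be the disjoint union of the standard sets of the symmetric groups making up $W_s$. Both $\Lambda$ and $\ZZ[I_1]$ map to the weight lattice of $\Delta_s$. Let $\hat\Lambda$ be their fiber product. It contains $\ZZ\Delta_s$ diagonally, and the quotient is free with trivial $W_s$-action. Choose a basis $I_0$ of this quotient, and put $I=I_0\sqcup I_1$.

Then $\hat\Lambda$ is the kernel of a surjection $\ZZ[I]\to\Lambda_+:=\ZZ[I_1]/\ZZ\Delta_s$. With $\Lambda_-=\ker(\hat\Lambda\to\Lambda)$ we obtain a complex of $W_s$-lattices
\begin{equation}\label{E:monad}
\Lambda_-\xrightarrow{\ u\ }\ZZ[I]\xrightarrow{\ v\ }\Lambda_+ .
\end{equation}
Its cohomology is $\Lambda$, in the middle, and $W_s$ acts trivially on $\Lambda_\pm$. The roots and coroots of $\Delta_s$ are the differences of basis vectors from one orbit.

Let $\fa^s\subset\Hom(\ZZ[I]/\Lambda_-,\mathbb G_a)$ be the open set where the roots outside $\Delta_s$ are invertible. Replace the coordinates in each orbit by the monic polynomial having them as roots. This gives a finite flat map $\fa^s\to\fc^s$. Here $\fc^s$ is open in the space of tuples of polynomials whose sums of roots satisfy the linear equations given by $u$. The vector group $E_s=\Hom(\Lambda_+,\mathbb G_a)$ acts on $\fc^s$ by translating roots.

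Let $\pi:\Sigma\to\fc^s$ be the disjoint union of the zero schemes of these polynomials, with coordinate $y$. Over $\fa^s$ it has sections $\sigma_j$, $j\in I$. We call $\fc^s$ a \emph{chart} and $\Sigma$ its \emph{spectral cover}.

\begin{Lem}\label{L:chart}
There is an \'etale map $\fc^s/E_s\to\fc$ with $\fc^s\times_\fc\fa=W\times^{W_s}\fa^s$. Over $\fc^s$ the groups $J$ and $\check J$ are the middle cohomology of the complexes
$$\Lambda_-\otimes\Gm\xrightarrow{u}\pi_*\Gm\xrightarrow{v}\Lambda_+\otimes\Gm,\qquad
\Lambda_+^*\otimes\Gm\xrightarrow{v^*}\pi_*\Gm\xrightarrow{u^*}\Lambda_-^*\otimes\Gm .$$
The left arrows are given by pull-backs and the right arrows by norms.
\end{Lem}

\begin{proof}
The middle cohomology is flat and affine. Indeed, the right arrow is a fiberwise surjection of smooth groups, and the left arrow is a closed embedding of a torus. So the codimension two argument applies to all the assertions, including the descent of $\fa^s\to\fc$.

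Over $\fa^{rs}$ they are clear. In characteristic $0$ the first one holds because stabilizers in $W$ are generated by reflections. Replacing $\pi_*\Gm$ by a product of general linear groups, we see that the middle cohomology is the regular centralizer of a reductive group with Weyl group $W_s$. In characteristic $0$ a regular centralizer is the group of equivariant maps from the cameral cover to the torus on which each root equals $1$ along its wall \cite[2.4.7]{Ngo}. This description gives the required isomorphisms.
\end{proof}

\begin{Lem}\label{L:forms}
Let $U\to\fc^s$ be a map from a $k$-scheme which is smooth over $\fc_k$. Let $\Sigma_1\to U$ be the zero scheme of one of the polynomials. A rational $1$-form $\omega$ on $U$ whose pull-back to $\Sigma_1$ is regular is itself regular.
\end{Lem}

\begin{proof}
Let the polynomial be $h=y^n+a_1y^{n-1}+\dots+a_n$, with $n\ge2$. Suppose $\omega$ has a pole. Multiply it by the least power of a local equation that removes the pole, and evaluate at a general point $z$ of the polar divisor. We get a non-zero covector $\zeta\in T_z^*U$ which vanishes in $\Omega^1_{\Sigma_1}\otimes k[y]/(h_z)$.

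Hence $\zeta=c\,dh$ with $c\in k[y]/(h_z)$, and $c$ is a unit because $\zeta\ne0$. It follows that $\partial_yh_z=0$ as a polynomial, so $p\mid n$. It also follows that all $da_i(z)$ are multiples of $\zeta$.

Now $E_s\times U\to\fc^s$ is smooth. Since $\partial_yh_z=0$, translations do not move $h_z$ to first order. So the linear map $(a_1,\dots,a_n)$ on $\fc^s_k$ has rank $\le1$. But $a_2,\dots,a_n$ are free coordinates. Thus $n=p=2$ and $a_1=0$ identically. In that case $a_1$ is the reduction of a root, which contradicts $(*)$.
\end{proof}

\section{$\cD$-modules on $\Bun_G$ and the Hitchin fibration}\label{S:main}

\subsection{The Hitchin base}
Let $\fc_K\to C$ be the twist of $\fc$ by $K$, and let $\cB$ be its stack of sections. Call a geometric point $b\in\cB$ \emph{admissible} if three conditions hold:
\begin{itemize}
\item $b$ generically lies in $\fa^{rs}/W$;
\item $b$ has type $A$ at every point of $C$;
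\item the spectral covers of the charts pull back to smooth curves.
\end{itemize}
The last condition does not depend on the chart. Indeed, the covers are normalizations in quotients of $\fa^{rs}$, and passing to a smaller $\Delta_s$ only splits them and changes the trivial sheets. Admissible points form an open substack $\cB^0$.

For $GL(n)$ this is the locus of smooth spectral curves. (Such a curve is separable over $C$, since otherwise its tangent bundle would be the pull-back of $K$.) For $p\nmid|W|$ it contains the sections transversal to the discriminant.

\begin{Lem}\label{L:base}
The stack $\cB$ is smooth and irreducible, and $C\times\cB\to\fc_K$ is smooth. A general section with trivial $N^-$-torsor is admissible.
\end{Lem}

\begin{proof}
Let $\ell$ be the semisimple rank. The twist of $N^-$ is an extension of $K^{\oplus\ell}$ by bundles $K^j$ with $j>1$. So its torsors form a smooth gerbe over $H^1(K)^\ell=\mathbb A^\ell$. The affine bundle attached to $e+\fb^-$ is an extension of an $\fa\otimes K$-torsor by bundles $K^j$ with $j>1$. The class of this torsor is a linear function on $\mathbb A^\ell$. Thus $\cB$ is a bundle of affine spaces over a gerbe over a linear subspace. Evaluation is smooth because all $K^j$ are globally generated.

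Now take the trivial torsor. Sections have arbitrary values at every point. They have arbitrary $1$-jets at every point which is not a ramification point of a hyperelliptic map, hence at all but finitely many points. So it suffices to see that the $1$-jets violating the last two conditions have codimension $\ge2$.

For the type this was shown in \S\ref{SS:chart}. Over a point of type $A$ on a wall, a general tangent vector gives smooth curves. Indeed, the constant term of each polynomial of degree $\ge2$ is a free coordinate on $\fc^s$.
\end{proof}

\subsection{Cameral covers}\label{SS:cam}
Call a family of admissible sections over a scheme $S$ \emph{versal} if $C\times S\to\fc_K$ is smooth. Any scheme smooth over $\cB^0$ is versal.

We also need a versal family in mixed characteristic. Lift $(C,K^{1/2})$ to a finite extension of $R$. Let $S_R$ be the admissible locus in the affine space of sections with trivial $N^-$-torsor. It is connected, and its special fiber is non-empty. Everything below that involves neither forms nor connections applies to it as well.

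For versal $S$, let $Y\to C\times S$ be the pull-back of $\fa\to\fc$. It has a smooth map $s:Y\to\fa\otimes K$. So $Y$ and its walls $Y_\alpha$ are smooth over the ground ring, though not over $S$. The superscript $\circ$ denotes the complement of the walls or of their image.

Every geometric fiber $Y_b$ has only constant functions. For the constant section $e$ this holds because $\cO_{Y_b}$ is the sum of $\cO_C$ and negative powers of $K$. The general case follows by contraction and semicontinuity. Each $Y_\alpha$ is a relative ample divisor, so it is finite and faithfully flat over $S$.

For an \'etale $U\to C\times S$ lifted to a chart, we write $\Sigma\to U$ for the spectral cover and put $Y_s=U\times_{\fc^s}\fa^s$.

\subsection{Abel--Jacobi maps}\label{SS:AJ}
Let $P$ and $\check P$ be the stacks of $J$-torsors and $\check J$-torsors on $C$, over $\cB^0$ or over a versal $S$. They are algebraic by \cite{HR}. The Lie complex of $J$ lies in degrees $0$ and $1$, and its first cohomology has finite support on each curve. So its second hypercohomology vanishes, and $P$ is smooth over the base. The same holds for $\check P$.

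Work in a chart $U$. For a $U$-scheme with corresponding point $x$ of $C$, consider the relative Cartier divisors on $\Sigma$ which are supported over $x$ and whose image under $v$ lies in $\Lambda_+\cdot[x]$. They form a sheaf $\on{Div}_1$ on $U$. The sections $\sigma_j$ show that there is an exact sequence of fppf sheaves
\begin{equation}\label{E:div}
0\to\on{Div}_0\to\on{Div}_1\to\Lambda_+\to0 .
\end{equation}
By Lemma \ref{L:chart}, a section of $\on{Div}_0$ gives a $J$-torsor trivialized away from $x$. This defines a homomorphism $\on{Div}_0\to P$.

For $\mu\in\ker v\subset\ZZ[I]$ and $\tx\in Y_s$, apply it to $\sum\mu_j\sigma_j(\tx)$. If $\mu\in\Lambda_-$, this divisor is pulled back from $U$ and gives the trivial modification. So the result depends only on the class $\lambda\in\Lambda$ of $\mu$. For $\tx\in Y^\circ$ it is the modification $\lambda(\cO(x))$, where $J$ is identified with $T$ at $\tx$. By Hartogs' lemma on $C\times Y$, the local constructions glue to maps
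$$\AJ_\lambda:Y\to P.$$
They are additive in $\lambda$ and $W$-equivariant. For $\alpha\in\Delta$, the restriction of $\AJ_\alpha$ to $Y_\alpha$ is canonically trivial.

\begin{Prop}\label{P:ab}
The stack $P$ is abelian, with component group $\pi_1(G)$ and automorphism group the center $Z_G$. The same holds for $\check P$ and $\check G$.
\end{Prop}

\begin{proof}
A global section of $J$ over any base ring gives a map $Y\to T$, which determines it and is constant. By Lemma \ref{L:chart} each root equals $1$ on it along the corresponding wall. So it lies in $Z_G$. Conversely $Z_G\subset J$. Let $\bar P$ be the group algebraic space obtained by removing these automorphisms.

We show that $\bar P$ is separated. Take a torsor over a discrete valuation ring with closed point $b$, trivialized on the generic fiber. The order of the trivialization is a $W$-equivariant $\Lambda$-valued function $m$ on the set of irreducible components of $Y_b$.

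Use the chart of a point $\tx\in Y_b$. The group $W_s$ permutes the branches at $\tx$ transitively. Each orbit in $I$ gives a smooth curve with a single point over $x$, so the stabilizer of a branch is transitive on that orbit. By \eqref{E:monad} this stabilizer has the same invariants in $\Lambda$ as $W_s$. Hence $m$ takes one value on all the branches.

As $Y_b$ is connected, $m$ is constant, and so it is a central cocharacter. Correct the trivialization by this cocharacter. It then extends over the generic point of the closed fiber, and everywhere by Hartogs' lemma.

Over an algebraically closed field, every $J$-torsor is generically trivial, since $J$ is generically a torus and the function field is $C_1$. On a formal disc the torsor and its generic trivialization lift to $\ker v$, as $\Lambda_-\otimes\Gm$ is a split torus. So they come from a divisor in $\on{Div}_0$. Since $\Sigma$ is smooth, this divisor has the form $\sum\mu_j\sigma_j(\tx)$. Thus every geometric point of $P$ is a sum of points $\AJ_\lambda(\tx)$.

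It follows that each component of $\bar P$ is the image of a fiber power of $Y$, hence is proper. It also follows that $\Lambda/\ZZ\Delta=\pi_1(G)$ maps onto the component group of each fiber. The degree of the associated $G$-bundle shows that this map is injective.

Let $A$ be the neutral component of $\bar P$, and $P_0$ that of $P$. Evaluation at a section of $Y$ identifies $P_0$ with $A\times_{B(T/Z_G)}BT$. Since $A^\vee$ is divisible, the homomorphism $A\to B(T/Z_G)$ lifts to $BT$ fppf locally. So locally $P_0=A\times BZ_G$. This stack is divisible, hence the extension of $\pi_1(G)$ by it also splits locally.
\end{proof}

\subsection{The two open substacks}\label{SS:open}
The choice of $K^{1/2}$ allows us to twist Proposition \ref{P:reg} by $K$. It identifies $P$ with the open substack $M^0\subset T^*\Bun_G^{(1)}$ of everywhere regular Higgs bundles lying over $\cB^0$. It also gives a $\check G$-Higgs bundle $E_b$ for each $b\in\cB$.

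The element $e+s\in\check{\mathfrak g}$ commutes with itself. So it defines a section $\tau$ of $\on{Lie}\check J\otimes K$, which in a chart is the class of $y$. A \emph{$\tau$-connection} is a $\Fr^*\check J$-torsor on $X$ with a connection of $p$-curvature $\tau$. This notion is taken from \cite{CZ}.

Let $(E,\nabla)$ be a family of $\check G$-connections whose $p$-curvature $\psi$ is everywhere regular. Then $(E,\psi)$ defines a map from $X$ to the twist of $\fc=\fa/\Gamma$. Such a map is a finite flat cover with a map to $\fa$ and an action of $\Gamma$. All of these data are horizontal, because $\psi$ is.

The cover is the zero scheme of the vector field $\psi$ on the flag bundle of $E$. This vector field is the $p$-curvature of the flag bundle. So the cover has zero $p$-curvature, and by Cartier descent the map comes from a point $b\in\cB$. Isomorphisms $\Fr^*E_b\to(E,\psi)$ over $b$ form a $\tau$-connection. Conversely, a $\tau$-connection twists $\Fr^*E_b$ into such an $(E,\nabla)$.

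Let $\Loc^0\subset\Loc_{\check G}$ be the open substack where $\psi$ is everywhere regular and $b\in\cB^0$. It is the stack of $\tau$-connections over $\cB^0$. By Cartier descent, two $\tau$-connections differ by a $\check J$-torsor. So $\Loc^0$ is a pseudo-torsor under $\check P$.

\subsection{The main result}
Let $\theta$ be the canonical form on $P=M^0$, and let $\theta_0$ be its restriction to the zero section. Put $\theta_m=\theta-\theta_0$.

\begin{Thm}\label{T:main}
Assume $(*)$.
\begin{enumerate}
\item The gerbe $\cD$ on $M^0$ is isomorphic to $\cG(\theta_m)$, and the form $\theta_m$ is multiplicative.
\item Let $\cS$ be the stack of multiplicative splittings of $\cG(\theta_m)$. There are compatible isomorphisms $P^\vee\simeq\check P$ and $\cS\simeq\Loc^0$. In particular there is an equivalence $\Phi_G:D(\Loc^0)\simeq D(M^0,\cD)$.
\end{enumerate}
\end{Thm}

The last assertion follows from the others and Lemma \ref{L:FM}, since $p\theta_m=0$.

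\subsection{Proof of Theorem \ref{T:main}(1)}
Along the zero section the $G$-bundle reduces to the twist of $N^-$, and the Higgs field restricts to the character $e$ of its Lie algebra. So $\theta_0=dc$, where $c:\cB\to H^1(K)=\mathbb A^1$ is the class of the induced $K$-torsor. Every $\Gm$-gerbe on $\mathbb A^1$ is trivial, hence so is $\cG(\theta_0)$. We fix a trivialization.

Next, with the appropriate sign in Serre duality,
\begin{equation}\label{E:theta}
\theta(m+\AJ_\lambda(\tx))=\theta(m)+\lambda(s(\tx))
\end{equation}
as forms on $P\times_SY$. It suffices to check this for $\tx\in Y^\circ$. There the two bundles agree away from $x$ and reduce to $T$ near $x$. Their gluing functions differ by $(t-x)^{-\lambda}$, where $t$ is a local coordinate. The forms thus differ by the residue at $t=x$ of $\lambda(s)\,dx/(t-x)$, which is $\lambda(s(\tx))$.

Consider the form $\theta_m(m_1+m_2)-\theta_m(m_1)-\theta_m(m_2)$. By \eqref{E:theta} it is invariant under translations by Abel--Jacobi points. So it suffices to show that it vanishes on the neutral component of $P\times_SP$.

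All functions on this component come from $S$, and so does its relative cotangent complex. Hence relative $1$-forms are invariant, and our form is relatively zero. It is then pulled back from $S$. As it vanishes on the zero section, it is zero. \qed

\subsection{Cameral data}\label{SS:data}
Let $S$ be versal. A $\tau$-connection on $C\times S$, or on an \'etale open set of it, gives the following \emph{cameral datum}:
\begin{enumerate}
\item objects $L_\lambda\in\Conn(Y,\lambda(s))$, additive in $\lambda\in\Lambda$;
\item a $W$-equivariant structure on this collection;
\item for each $\alpha\in\Delta$, a trivialization of $L_\alpha$ on $Y_\alpha$.
\end{enumerate}
The trivializations exist because $\alpha$ is trivial on $\check J$ along $Y_\alpha$, by Lemma \ref{L:chart}. A $\check J$-torsor gives a similar datum, in which the $L_\lambda$ are line bundles.

\begin{Lem}\label{L:ff}
Both functors to cameral data are fully faithful.
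\end{Lem}

\begin{proof}
Taking differences, we must show that a trivialization of the datum of a $\check J$-torsor comes from a unique trivialization of the torsor. This is clear away from the branch divisor. By Hartogs' lemma it remains to work over the strict henselization $\cO$ at a generic point of that divisor.

Take the chart of a point $s$ above it, which is the generic point of a wall. Then $Y_s$ is the spectrum of a discrete valuation ring, and any $\alpha\in\Delta_s$ is a uniformizer. These functions are proportional, so $W_s$ acts on $\alpha$ by signs. Let $r$ be the ramification index over $\cO$.

Lift the torsor to $\ker u^*$, that is, to a line bundle on $\Sigma$ with trivialized norms. Lift its generic trivialization to a rational section $f$ of norm one. Let $m_j$ be the order of $f\circ\sigma_j$. By item (1), the functional $m$ on $\ZZ[I]$ vanishes on $\ker v$.

We claim that $r\mid m_j$ for all $j$. This is clear for $j\in I_0$. Otherwise choose $j'\ne j$ in the same orbit, with corresponding root $\alpha$. The reflection in $\alpha$ fixes $Y_\alpha$ and sends $\alpha$ to $-\alpha$. So $(f\circ\sigma_j)/(f\circ\sigma_{j'})$ equals $(-1)^{m_j}$ on $Y_\alpha$. By item (3) it equals $1$. Hence $\alpha^{m_j}$ is $W_s$-invariant and lies in the fraction field of $\cO$. This proves the claim.

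Thus $m=r\,v^*m'$ with $m'\in\Lambda_+^*$. Divide $f$ by $v^*m'(\varpi)$, where $\varpi$ is a uniformizer of $\cO$. We get a nowhere vanishing section which lifts the same trivialization.
\end{proof}

A multiplicative splitting $\xi\in\cS(S)$ also gives a cameral datum, namely $L_\lambda=\AJ_\lambda^*\xi$. This uses \eqref{E:theta} and the triviality of $\AJ_\alpha$ on $Y_\alpha$. The same formula applies to $\xi\in P^\vee(S)$.

\begin{Prop}\label{P:key}
The cameral datum of $\xi\in\cS(S)$ comes from a $\tau$-connection. That of $\xi\in P^\vee(S)$ comes from a $\check J$-torsor.
\end{Prop}

\begin{proof}
We prove the first assertion. For the second, omit the forms. By Lemma \ref{L:ff} we may work in a chart $U$ and shrink it in the \'etale topology.

Push out \eqref{E:div} along $\on{Div}_0\to P$. As $P$ is smooth and $\Lambda_+$ is free, the resulting extension splits after shrinking $U$. So $\on{Div}_0\to P$ extends to a homomorphism $\on{Div}_1\to P$. Restricting it to points of $\Sigma$ gives a map $\iota:\Sigma\to P$. On $Y_s$ we have
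\begin{equation}\label{E:iota}
\textstyle\sum_j\mu_j\,(\iota\circ\sigma_j)\simeq\AJ_\mu\qquad(\mu\in\ker v),
\end{equation}
additively and $W_s$-equivariantly.

Regard $y$ as a section of $K$ on $\Sigma$, hence as a $1$-form, and put $\eta=\iota^*\theta_m-y$. By \eqref{E:theta} and \eqref{E:iota}, $\sum\mu_j\sigma_j^*\eta=0$ for $\mu\in\ker v$. In particular $\sigma_j^*\eta$ depends only on the orbit of $j$, so it is $W_s$-invariant.

Thus, on the part of $\Sigma$ belonging to one orbit, $\eta$ is the pull-back of a rational form on $U$. This form is regular by Lemma \ref{L:forms}. Hence $\eta$ is given by a homomorphism $\omega:\Lambda_+\to\Omega^1(U)$, composed with $v$. After shrinking $U$, trivialize the gerbes $\cG(\omega(\cdot))$ additively.

Now $\iota^*\xi$ becomes an object $L\in\Conn(\Sigma,y)$, and \eqref{E:iota} gives equivariant isomorphisms
\begin{equation}\label{E:L}
\textstyle\bigotimes_j\sigma_j^*L^{\mu_j}\simeq\AJ_\mu^*\xi\qquad(\mu\in\ker v).
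\end{equation}
For $\mu\in\Lambda_-$ the right side is trivial. The left side is the pull-back of the norm of $L$ prescribed by $\mu$. This norm has zero $p$-curvature, so it is a line bundle on $U$. Its trivialization over $Y_s$ is $W_s$-invariant. It descends to $U$, because $\cO_{Y_s}^{W_s}=\cO_U$ by normality.

So $L$ defines a connection on a torsor under $\Fr^*\ker u^*$. By Lemma \ref{L:chart} this induces a $\tau$-connection. The isomorphisms \eqref{E:L} identify its cameral datum with that of $\xi$. They respect item (3), since on both sides the trivialization on a wall comes from the equality $\sigma_j=\sigma_{j'}$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}(2)}\label{SS:iso}
The stacks $P^\vee$ and $\cS$ are smooth over $\cB^0$, so their smooth charts are versal. Lemma \ref{L:ff} and Proposition \ref{P:key} therefore give a homomorphism $\mathfrak D:P^\vee\to\check P$ and a $\mathfrak D$-equivariant map $\cS\to\Loc^0$. Since $\cS$ is a torsor and $\Loc^0$ is a pseudo-torsor, it suffices to show that $\mathfrak D$ is an isomorphism.

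On automorphism groups, $\mathfrak D$ is the standard isomorphism $\Hom(\pi_1(G),\Gm)\simeq Z_{\check G}$.

For $\tx\in Y^\circ$ and $\chi\in\Lambda^*$, consider the point $m\mapsto\chi(m_{\tx})$ of $P^\vee$. Its cameral datum is trivialized away from $x$, and has $L_\lambda=\cO(\sum_w\langle\lambda,w\chi\rangle\,w\tx)$. This is the datum of the point $\AJ_\chi(\tx)$ of $\check P$. So $\mathfrak D$ is surjective on component groups. Both groups are isomorphic to the finitely generated group $\pi_1(\check G)$, so $\mathfrak D$ is bijective on them.

It remains to treat the map $A^\vee\to\check A$ of abelian schemes. The locus where it is an isomorphism is open and closed. The construction also works over $S_R$, and by Lemma \ref{L:ff} it agrees with the given one on the special fiber. Both $\cB^0$ and $S_R$ are connected. So we may pass to the geometric generic point of $S_R$, and then to $\mathbb C$. There $Y$ is a smooth connected curve.

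Let $\mathcal L$ be the complex $\exp:\on{Lie}J\to J$ of analytic sheaves on $C$, in degrees $0$ and $1$. Define $\check{\mathcal L}$ in the same way. Then $H_1(A,\ZZ)$ is $H^1(C,\mathcal L)$ modulo torsion, a lattice in $H^1(Y,\Lambda_{\mathbb Q})^W$.

By Lemma \ref{L:chart}, $\mathcal L$ is locally the complex $\Lambda_-\to\pi_*\ZZ\to\Lambda_+$. As $\Sigma$ is smooth, $\pi_*\ZZ$ is self-dual, and pull-back is dual to trace. So the natural duality away from the branch points extends to an isomorphism $\check{\mathcal L}\simeq R\mathcal Hom(\mathcal L,\ZZ)$. By Verdier duality, $H_1(A,\ZZ)$ and $H_1(\check A,\ZZ)$ are dual lattices for $|W|^{-1}$ times the cup product on $Y$.

The map $H^1(Y,\Lambda)=H_1(Y,\ZZ)\otimes\Lambda\to H_1(A,\ZZ)$ induced by $\AJ$ is $\sum_ww$. So its transpose identifies $H_1(A^\vee,\ZZ)$ with that dual lattice in $H^1(Y,\Lambda^*_{\mathbb Q})^W$. By the definition of $\mathfrak D$, this transpose is $H_1(\mathfrak D)$ up to sign. Hence $\mathfrak D$ is an isomorphism. \qed

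\section{Odd orthogonal groups in characteristic $2$}\label{S:odd}

\subsection{The spectral curves}
If $(*)$ fails, then $p=2$ and $G$ is the product of a group satisfying $(*)$ and of groups $SO(2n+1)$. Our equivalences are given by kernels and remain equivalences after any base change, so they can be multiplied. To finish the proof of Theorem \ref{T:intro} we may thus take $G=SO(2n+1)$ and $\check G=Sp(2n)$.

The group $\tG=GSpin(2n+1)$, with dual $GSp(2n)$, satisfies $(*)$. In this section $\fc$, $\fv$, $J$ and $\check J$ refer to $\tG$. Let $y_i$ and $\nu-y_i$ be the weights of the standard representation of $GSp(2n)$. Then $\nu$ is the central cocharacter of $\tG$, and $\mathfrak g^*\subset\fv$ is the hyperplane $\nu=0$.

By the codimension two argument, $\fc$ is the affine space of pairs $(\nu,h)$, where $h(z)=\prod(z-y_i(\nu-y_i))$. In particular the map $\fv^{reg}\to\fc$ extends to $\fv$. Define covers $\Sigma\to\oS\to\fc$ by
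$$\oS:\ h(z)=0,\qquad\Sigma:\ y^2-\nu y+z=0 .$$
Omitting direct images from the notation, we have
$$J=(\mathbb G_{m,\Sigma}\times\Gm)/\mathbb G_{m,\oS},\qquad
\check J=\mathbb G_{m,\Sigma}\times_{\mathbb G_{m,\oS}}\Gm .$$
The quotient is by $a\mapsto(a,\Nm a^{-1})$, and the fiber product uses the norm from $\Sigma$ to $\oS$. These groups are flat and affine, so it suffices to check the formulas in characteristic $0$. The second is the usual centralizer in $GSp(2n)$. In the first, both sides are the neutral component of the group of $W$-equivariant maps to the torus, because the center of $\tG$ is connected.

Let $\cB^1$ be the open subset of the Hitchin base of $\tG$ defined by the following conditions. The curve $\oS$ is smooth and $\Sigma$ is integral. If $\Sigma$ is singular over $x\in C$, then it has only one singular point over $x$, and $\oS$ is \'etale over $x$. Put $\cB^0=\cB^1\cap\{\nu=0\}$.

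This set is non-empty. For $\nu=0$ the singular points of $\Sigma$ are given by $h=\partial_th=0$, where $t$ is a coordinate on $C$. So the excluded $1$-jets of $h$ have codimension $\ge2$. All $1$-jets occur at all but finitely many points of $C$. At the remaining points a general $h$ is separable, and for $n\ge2$ its constant term has an arbitrary $1$-jet. Finally, $\Sigma$ is then generically smooth and homeomorphic to the smooth connected curve $\oS$, so it is integral.

Let $\Loc^0\subset\Loc_{Sp(2n)}$ consist of the connections whose $p$-curvature has characteristic polynomial $h(y^2)$ with $h\in\cB^0$. Let $M^0\subset T^*\Bun_G^{(1)}$ consist of the Higgs bundles over $\cB^0$ which are regular wherever $\oS\to C$ is not \'etale. Define $\widetilde M\subset T^*\Bun_{\tG}^{(1)}$ over $\cB^1$ in the same way.

\begin{Thm}\label{T:odd}
There is a $\cB^0$-linear equivalence $D(\Loc^0)\simeq D(M^0,\cD)$.
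\end{Thm}

The proof uses two lemmas. Write $\oPic$ for the compactified Picard stack of $\Sigma$ over $\cB^1$.

\begin{Lem}\label{L:model}
We have $\widetilde M\simeq(\oPic\times\Pic C)/\Pic\oS$. Consequently $M^0\simeq(\oPic/\Pic\oS)|_{\nu=0}$.
\end{Lem}

\begin{proof}
Work first over $R$. Consider the stack over $\fc$ of pairs $(E,L)$. Here $E$ is a rank $2$ bundle on $\oS$ with an endomorphism of trace $\nu$ and determinant $z$, and $L$ is a line bundle on the base. Let $\mathfrak m$ be its quotient by line bundles on $\oS$, acting as in the formula for $J$. The open part of $\mathfrak m$ where $E$ is invertible on $\Sigma$ is $BJ=\fv^{reg}/\tG$. We claim that this identification extends to $\mathfrak m\simeq\fv/\tG$ over the locus where $\oS$ is \'etale.

\'Etale locally on that locus, $\mathfrak m$ is the quotient of a smooth scheme of $n$-tuples of $2\times2$ matrices by the reductive group $G'=(GL(2)^n\times\Gm)/\Gm^n$. Both $G'$ and $\tG$ are closed subgroups of $GL(2^n)$, by the tensor product and by the spin representation.

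The two resulting vector bundles on $BJ$ are isomorphic locally on $\fc$. Indeed, the cover which Lemma \ref{L:min} attaches to the spin representation is the product of the $n$ double covers making up $\Sigma$. By that lemma the spin bundle is $L\otimes E_1\otimes\dots\otimes E_n$, where the $E_i$ are the components of $E$.

So the $GL(2^n)$-torsor extends from $BJ$ to both stacks. The quotients $GL(2^n)/\tG$ and $GL(2^n)/G'$ are affine, the subgroups being reductive. In both stacks the complement of $BJ$ has codimension $\ge2$. By Hartogs' lemma the two reductions and their Higgs fields extend, and so do the isomorphisms showing that the resulting maps are mutually inverse. This proves the claim.

Now take sections over $C$. Where $\oS$ is not \'etale, $\Sigma$ is smooth and every section of $\mathfrak m$ is regular. Locally on the base, sections lift to pairs $(E,L)$, since a curve over an algebraically closed field has trivial Brauer group. This gives the first assertion. The second follows because $\Bun_{\tG}\to\Bun_G$ is a $\Pic C$-torsor.
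\end{proof}

\begin{Lem}\label{L:fact}
The total space of $\oPic$ over $\cB^1$ is locally factorial.
\end{Lem}

\begin{proof}
It is a local complete intersection. By Grothendieck's theorem \cite[XI.3.14]{SGA2} it suffices to show that it is regular in codimension $\le3$.

A sheaf $F$ is invertible on one of finitely many partial normalizations $\Sigma'$, say of colength $m$. Such sheaves have codimension $m$ in their fiber. The conductor subscheme $Z\subset\Sigma$ has length $m$ and embeds in $C$, and $F$ is locally isomorphic to $I_Z^\vee=\cO_{\Sigma'}$. By the Abel map, $\oPic$ is smooth at $F$ if the relative Hilbert scheme is smooth over $k$ at $Z$. This holds if the tangent space of $\cB^1$ maps onto $H^0(K^{2n}|_Z)$.

For $n\ge2$ and $m\le3$ it suffices to vary the constant term of $h$, since $(2n-1)(2g-2)>3$. For $n=1$ the tangent space is $H^0(\Sigma,\omega_\Sigma)$. The map is then onto by duality, because $h^0(\cO_{\Sigma'})=1$.
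\end{proof}

\subsection{Proof of Theorem \ref{T:odd}}
Let $\mathcal T$ be the stack of $\tau$-connections over $\cB^1$. Its points are pairs $L\in\Conn(\Sigma,y)$, $L'\in\Conn(C,\nu)$ with an isomorphism $\Nm L\simeq L'|_{\oS}$. Gerbes on curves split, and the norm is surjective. So $\mathcal T$ is a torsor under $\check P=\Pic\Sigma\times_{\Pic\oS}\Pic C$.

The Deligne pairings on $\Sigma$ and $C$ give a pairing $\widetilde M\times\check P\to B\Gm$, additive in $\check P$. Pushing $\mathcal T$ out along it gives a gerbe $\beta$ on $\widetilde M$. Over the admissible locus this pairing is inverse to $\mathfrak D$, since $\langle\cO(\sigma),L\rangle=L_\sigma$. So Theorem \ref{T:main} gives a multiplicative isomorphism $\cD\simeq\beta$ on a dense open substack of $\widetilde M$.

Under the action of $\Pic C$, the gerbes $\cD$ and $\beta$ change by the corresponding gerbes for the group $\Gm$ on $\Pic C\times H^0(K)$. Theorem \ref{T:main} for $\Gm$ identifies the latter two over all of $H^0(K)$. This identification agrees with the one for $\tG$, since both are given by $L'=\AJ_\nu^*\xi$.

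Hence $\cD\otimes\beta^{-1}$ descends to $\widetilde M/\Pic C=\oPic/\Pic\oS$, and it is trivial on a dense open substack. A trivialization is a twisted line bundle. It extends to a twisted reflexive sheaf of rank one, which is invertible by Lemma \ref{L:fact}. So the descended gerbe is trivial.

Now put $\nu=0$. The trivial connection $L'$ reduces $\mathcal T$ to a torsor $\mathcal T_0$ under $\check P_0=\ker(\Pic\Sigma\to\Pic\oS)$. This descends $\beta$ to the gerbe $\beta_0$ on $M^0$ obtained by pushing out $\mathcal T_0$. The trivial connection corresponds to the canonical splitting of $\cD$ on the zero section of $T^*\Pic C$. That splitting descends the gerbe $\cD$ of $\Bun_{\tG}$ to the gerbe $\cD$ of $\Bun_G$. We conclude that $\cD\simeq\beta_0$ on $M^0$.

Let $E\in\Loc^0$ and $L\in\mathcal T_0$ lie over the same point. The $p$-curvature makes $E$ a module on $X\times_C\Sigma$. Then $E\otimes L^{-1}$ has zero $p$-curvature and descends to a point of $\oPic$.

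By duality for $\oS\to C$, the symplectic form $(\ ,\ )$ amounts to an $\cO_{\oS}$-bilinear form with values in $\omega_{\oS/C}=K^{2n-2}$. This form is alternating, because $(z^ia,a)=(y^ia,y^ia)=0$. After twisting the sheaf by $K^{1/2-n}$, the form becomes a trivialization of the norm. The construction is reversible, so
$$\Loc^0=\mathcal T_0\times^{\check P_0}\Nm^{-1}(\cO).$$

Finally, $\cQ(F,F'\otimes L)=\cQ(F,F')\otimes\langle F,L\rangle$ for $L\in\check P_0$. So the kernel of Corollary \ref{C:prym} descends to a $\beta_0$-twisted sheaf on $M^0\times_{\cB^0}\Loc^0$. By that corollary, the resulting functor is an equivalence wherever $\mathcal T_0$ is trivial. By flat descent it is an equivalence. \qed

\section{The Hecke eigenvalue property}\label{S:hecke}

\subsection{The Hecke functors}
We assume $(*)$ and return to the notation of Section \ref{S:main}. Let $\lambda\in\Lambda$ be antidominant, with stabilizer $W_\lambda$. Let $d$ be the dimension of its orbit $\on{Gr}_\lambda$ in the affine Grassmannian.

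Let $Z_\lambda$ classify the following data: a point $(F,\phi)\in M^0$, a point $x\in C$, and a modification $F'$ of $F$ at $x$ of type $\lambda$ on which $\phi$ has no pole. Types are normalized so that $\AJ_\lambda(\tx)$ has type $\lambda$ for $\tx\in Y^\circ$. This is the cotangent correspondence of the smooth Hecke stack. It has maps
$$M^0\times T^*C\xleftarrow{\ r\ }Z_\lambda\xrightarrow{\ q\ }T^*\Bun_G^{(1)},$$
where $q$ remembers $(F',\phi)$. The two canonical forms have the same pull-back to $Z_\lambda$.

For minuscule $\lambda$ we shall see that $Z_\lambda$ is smooth and that $q$ lands in $M^0$. Following \cite[\S5]{BB}, we then define
$$\mathbf H_\lambda(\mathcal M)=r_*q^*\mathcal M\otimes K^{d/2}.$$
For $GL(n)$ these are the functors of \cite{BB}, normalized by the twist $K^{d/2}$.

Let $\cE$ be the universal connection on $\Loc^0\times X$. Let $V_\lambda$ be the dual Weyl module of $\check G$ with lowest weight $\lambda$. Write $\Phi_{G,X}$ for $\Phi_G$ applied along the first factor of $\Loc^0\times T^*C$.

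\begin{Thm}\label{T:hecke}
For minuscule $\lambda$ there is an isomorphism
$$\mathbf H_\lambda(\Phi_G(\mathcal F))\simeq\Phi_{G,X}(\mathcal F\otimes V_\lambda(\cE)),$$
functorial in $\mathcal F\in D(\Loc^0)$. For arbitrary $\lambda$ the same holds over $(C\times\cB^0)^\circ$, with $V_\lambda(\cE)$ replaced by its direct summand on which $\check J$ has weights in $W\lambda$.
\end{Thm}

\begin{proof}
Let $\lambda$ be minuscule. Let $Y_\lambda\to C\times\cB^0$ be the pull-back of $\fc_Q$, where $W_Q=W_\lambda$. It is smooth over $k$, and $Y\to Y_\lambda$ is finite and faithfully flat.

A modification of type $\lambda$ is a parabolic reduction of $F_x$. The field $\phi$ acquires no pole exactly when $\phi(x)$ annihilates the nilradical. By Lemma \ref{L:min} for $(G,\mathfrak g^*)$ we get
$$Z_\lambda=P\times_{\cB^0}Y_\lambda .$$

On $P\times_{\cB^0}Y$ the map $q$ equals $(m,\tx)\mapsto m+\AJ_\lambda(\tx)$. Indeed, the two families of Higgs bundles agree away from $x$, and also for $\tx\in Y^\circ$. So they agree outside codimension two, hence everywhere. Thus $q$ lands in $M^0$, the map $\AJ_\lambda$ descends to $a:Y_\lambda\to P$, and $q$ is translation by $a$. In particular $q$ is flat. By \eqref{E:theta}, the second component of $r$ is $\lambda(s)$.

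Let $\cP$ be the universal splitting on $P\times_{\cB^0}\Loc^0$. It is multiplicative, so
$$q^*\cP\simeq\cP\otimes\bar L,\qquad \bar L=a^*\cP\in\Conn(Y_\lambda\times_{\cB^0}\Loc^0,\lambda(s)).$$
By the construction of the isomorphism $\cS\simeq\Loc^0$, the pull-back of $\bar L$ to $Y$ is the object $L_\lambda$ in the cameral datum of $\cE$.

Now apply Lemma \ref{L:min} for $(\check G,\check{\mathfrak g})$ to the $p$-curvature of $\cE$. It identifies $V_\lambda(\cE)$, horizontally, with the direct image of a line bundle with connection $\mathcal N$ on $X\times_CY_\lambda$. Over $Y$, the $\check T$-torsor of the Borel reduction of $E_b$ sends $\lambda$ to $K^{d/2}$. So $\mathcal N$ pulls back to $L_\lambda\otimes K^{d/2}$.

By equivariance we get $\mathcal N\simeq\bar L\otimes K^{d/2}$ over $Y_\lambda^\circ$. This isomorphism extends over $Y_\lambda$, because it does so after the faithfully flat base change to $Y$. Therefore
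$$\mathbf H_\lambda(\cP)\simeq\cP\otimes V_\lambda(\cE).$$
Flat base change and the projection formula give the first assertion.

For arbitrary $\lambda$, work over $(C\times\cB^0)^\circ$. The function $\prod_{\alpha\in\Delta}\alpha$ extends to an invariant polynomial on $\mathfrak g^*$. So $\phi$ is regular semisimple at $x$ on $F'$ as well as on $F$. The modification is then a $T$-fixed point of $\on{Gr}_\lambda$. These points form the reduced scheme $W\lambda$, so $Z_\lambda=P\times_{\cB^0}Y_\lambda^\circ$. The same computation applies, and the direct image of $\mathcal N$ is the summand in the statement.
\end{proof}

\subsection{Hecke eigenmodules}
For a $k$-point $\cE$ of $\Loc^0$, let $\on{Aut}_\cE$ be the image under $\Phi_G$ of the corresponding skyscraper sheaf. Theorem \ref{T:hecke} gives the following.

\begin{Cor}
The object $\on{Aut}_\cE\in D(M^0,\cD)$ is non-zero, and
$$\mathbf H_\lambda(\on{Aut}_\cE)\simeq\on{Aut}_\cE\boxtimes V_\lambda(\cE)$$
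for every minuscule $\lambda$. For $GL(n)$ this applies to all exterior powers of $\cE$, in every characteristic.
\end{Cor}

\begin{thebibliography}{SGA2}
\bibitem[AIK]{AIK} A.~Altman, A.~Iarrobino, S.~Kleiman, \emph{Irreducibility of the compactified Jacobian}, in: Real and complex singularities (Oslo, 1976), 1--12.
\bibitem[AK]{AK} A.~Altman, S.~Kleiman, \emph{Compactifying the Picard scheme}, Adv. Math. 35 (1980).
\bibitem[Ar]{Ar} D.~Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane singularities}, arXiv:1001.3868.
\bibitem[BB]{BB} R.~Bezrukavnikov, A.~Braverman, \emph{Geometric Langlands correspondence for $\cD$-modules in prime characteristic: the $GL(n)$ case}, arXiv:math/0602255.
\bibitem[B\v C]{BC} A.~Bouthier, K.~\v Cesnavi\v cius, \emph{Torsors on loop groups and the Hitchin fibration}, arXiv:1908.07480.
\bibitem[BFN]{BFN} D.~Ben-Zvi, J.~Francis, D.~Nadler, \emph{Integral transforms and Drinfeld centers in derived algebraic geometry}, J. Amer. Math. Soc. 23 (2010).
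\bibitem[CZ]{CZ} T.-H.~Chen, X.~Zhu, \emph{Geometric Langlands in prime characteristic}, arXiv:1403.3981.
\bibitem[DG]{DG} R.~Donagi, D.~Gaitsgory, \emph{The gerbe of Higgs bundles}, Transform. Groups 7 (2002).
\bibitem[DP]{DP} R.~Donagi, T.~Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. 189 (2012).
\bibitem[Gr]{Gr} M.~Groechenig, \emph{Moduli of flat connections in positive characteristic}, arXiv:1201.0741.
\bibitem[HR]{HR} J.~Hall, D.~Rydh, \emph{Coherent Tannaka duality and algebraicity of Hom-stacks}, Algebra Number Theory 13 (2019).
\bibitem[HS]{HS} D.~Holt, N.~Spaltenstein, \emph{Nilpotent orbits of exceptional Lie algebras over algebraically closed fields of bad characteristic}, J. Austral. Math. Soc. 38 (1985).
\bibitem[Ng]{Ngo} B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[Ri]{Ri} S.~Riche, \emph{Kostant section, universal centralizer, and a modular derived Satake equivalence}, arXiv:1411.3112.
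\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.
\bibitem[Xue]{Xue} T.~Xue, \emph{Nilpotent coadjoint orbits in small characteristic}, arXiv:1112.2399.
\end{thebibliography}

\end{document}
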